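\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}

\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Capacity region of the quantum broadcast channel\\ with non-signalling assistance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the capacity region of every finite-dimensional quantum broadcast channel, for any number of receivers and any pattern of private and common classical messages, when the parties share non-signalling correlations. The region is computable, and is described by states on a single copy of the input and outputs. For classical channels, Yao and Jafar showed that the answer is Sato's outer bound. We show that this fails already for a classical-quantum channel with a binary input and two qubit outputs. The missing inequalities are given by a non-commutative geometric mean. The proof rests on matching one-shot inner and outer bounds, and also determines the non-signalling capacity region of every one-hop network with classical inputs. For classical networks, including the interference channel, the region is given by finitely many mutual information inequalities.
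\end{abstract}

\section{Introduction}
A quantum broadcast channel $\cN$ takes a system $A$ from one sender and delivers systems $B_1,\dots,B_K$ to $K$ separated receivers. The sender holds several classical messages, each wanted by some of the receivers. One asks at which rates all of them can be delivered reliably. We answer this question when the parties may share an arbitrary \emph{non-signalling} device, that is, a joint operation through which no group of parties can convey anything to the others. Shared randomness and entanglement are special cases.

\paragraph{Sato bound:} The error of a receiver depends only on its own marginal channel. Sato~\cite{sato} obtained an outer bound by choosing the worst joint channel with the given marginals and letting the receivers cooperate. Yao and Jafar~\cite{yj} recently proved that non-signalling codes reach this bound.
\begin{theorem}[\cite{yj}]\label{thm:yj}
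For a classical broadcast channel with private messages, the non-signalling capacity region consists of the rates that satisfy, for some input distribution,
\[
\sum_{k\in S}R_k\le \min I[X;Y_S]\qquad\text{for every set $S$ of receivers.}
\]
The minimum is over channels from $X$ to $Y_S=(Y_k)_{k\in S}$ with the given marginals $p(y_k\mid x)$.
\end{theorem}

\paragraph{Motivation:} Radhakrishnan, Sen and Warsi~\cite{rsw} proved a one-shot form of Marton's inner bound~\cite{marton} for classical-quantum broadcast channels, which completed the asymptotic argument of Savov and Wilde~\cite{sw}. One would like inner bounds that meet a converse and yield a capacity formula. Marton's single-letter region cannot be that formula, since it falls short even for some classical channels~\cite{hll}. For a single receiver, non-signalling codes are the operational counterpart of the hypothesis testing converse~\cite{matthews,lm}, and Theorem~\ref{thm:yj} shows that they make the general classical broadcast channel solvable. This raises two questions. Is the general quantum broadcast channel solvable too, and is the answer again Sato's bound? The answers are yes and no, respectively.

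\paragraph{Our results:} We need a mean of positive definite matrices $\tau_1,\dots,\tau_N$. Cut the unit circle into $N$ equal arcs. By the spectral factorization theorem~\cite{wm}, there is a matrix function $F$, bounded and analytic in the unit disc together with its inverse, such that $FF^\dagger=\tau_i$ almost everywhere on the $i$-th arc. It is unique up to a constant unitary on the right. The \emph{Szeg\H{o} mean} of the list is
\[
\Sz(\tau_1,\dots,\tau_N)=F(0)F(0)^\dagger .
\]
For commuting matrices it is $(\tau_1\cdots\tau_N)^{1/N}$, and for $N=2$ it is the usual matrix geometric mean.

Fix a pure state $\psi^{A'A}$ of full Schmidt rank, with $A'$ a copy of $A$, and let $\rho=\cN(\psi)$. For $S\subseteq[K]$, a state $\tilde\rho$ on $A'B_S$ is a \emph{coupling} if $\tilde\rho^{A'B_k}=\rho^{A'B_k}$ for all $k\in S$. For a state $\tau$ on $A'B_S$, consider the sets $G\subseteq S$ with $\tau^{A'B_G}=\rho^{A'}\otimes\tau^{B_G}$. Let $R(\tau)$ be the maximum, over these $G$, of the total rate of the messages wanted by some member of $G$. Put $R(\tau)=0$ if there is no such $G$.

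\begin{theorem}\label{thm:main}
The non-signalling capacity region of a quantum broadcast channel is the closure of the set of rate vectors for which there is a $\psi$ such that
\begin{equation}\label{eq:main}
\frac1N\sum_{i=1}^N R(\tau_i)\le D\big(\tilde\rho\,\big\|\,\Sz(\tau_1,\dots,\tau_N)\big)
\end{equation}
for all nonempty $S\subseteq[K]$, all couplings $\tilde\rho$, and all finite lists of positive definite states $\tau_i$ on $A'B_S$. If the channel has algebraic matrix entries, the region can be computed to any accuracy.
\end{theorem}

Here $D$ is the relative entropy. Lists of length one give the quantum form of Sato's bound: the messages wanted in $S$ have total rate at most $\min_{\tilde\rho}I[A';B_S]$. Longer lists cannot be omitted.

\begin{theorem}\label{thm:example}
Let the input be $x=\pm1$, and let each of two receivers obtain $(\sqrt2\ket0+x\ket1)/\sqrt3$. Sato's region contains a pair of private rates with sum $h(4/9)$, where $h$ is the binary entropy. The non-signalling sum capacity is strictly smaller.
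\end{theorem}

We prove Theorem~\ref{thm:main} in a form that also allows several senders, provided their inputs are classical (Theorem~\ref{thm:general}). If the outputs are classical as well, the answer is simple. Choose a set $S$ of receivers and arrange them, together with all senders, in a linear order $\pi$. Call a message \emph{late} if its sender comes after some receiver in $S$ who wants it. Let $R(\pi)$ be the total rate of the late messages. Subscripts $<k$ and $>k$ refer to the parties before and after receiver $k$.

\begin{theorem}\label{thm:classical}
Consider a classical network $p(y_1,\dots,y_K\mid x_1,\dots,x_L)$ in which each message has one sender and any nonempty set of receivers. Its non-signalling capacity region consists of the rates that satisfy, for some joint input distribution,
\begin{equation}\label{eq:classical}
R(\pi)\le\min\sum_{k\in S}I[X_{>k};Y_k\mid X_{<k}Y_{<k}]\qquad\text{for all $S$ and $\pi$.}
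\end{equation}
The minimum is over channels to $Y_S$ with the given marginals $p(y_k\mid x_1,\dots,x_L)$.
\end{theorem}

For the two-user interference channel this reads
\begin{align}
R_1&\le I[X_1;Y_1\mid X_2],\label{eq:ic1}\\
R_1+R_2&\le I[X_1X_2;Y_1]+\min I[X_2;Y_2\mid X_1Y_1],\label{eq:ic2}
\end{align}
together with the two inequalities obtained by exchanging the users.

\paragraph{Techniques:} Our device generates a channel input, tests the channel outputs against it, and hands the messages to the receivers who pass. Three difficulties arise.
\begin{enumerate}
\item[(a)] Such a device signals. We cancel the signalling by inclusion--exclusion, and then dominate the resulting negative terms by a small multiple of another non-signalling device. This gives one-shot inner and outer bounds that match (Theorem~\ref{thm:oneshot}).
\item[(b)] One test must reject several families of false channels, each at its own exponential rate. Quantum tests cannot simply be intersected. We view tests as polynomials in a purification, and use analytic discs to decide when a suitable polynomial exists.
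\item[(c)] The tests for different sets of receivers must be nearly jointly measurable. We arrange this by adding a few channel uses for tomography and permuting all uses at random.
\end{enumerate}

\begin{remark}
Our regions are outer bounds for unassisted and entanglement-assisted codes, but we do not determine those capacity regions. Also, we have no bound on the length $N$ needed in \eqref{eq:main}.
\end{remark}

\paragraph{Related work:} Further inner bounds for quantum broadcast channels appear in~\cite{yhd,dhl,hm,sen}. Xie, Wang and Duan~\cite{xwd} described non-signalling codes for quantum networks by semidefinite programs and derived converse bounds. For classical networks, such codes were studied by Quek and Shor~\cite{qs} and by Fawzi and Ferm\'e~\cite{ffbc,ffmac}. Theorem~\ref{thm:classical} contains Theorem~\ref{thm:yj}, and shows that the outer bound of~\cite{ffmac} for multiple access channels is tight. Inequality \eqref{eq:ic2} has the form of a genie-aided bound of Kramer~\cite{kramer}, with dependent inputs.

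Several of our tools have precursors. Lemma~\ref{lem:dominate} is an operator version of the completion of sub-non-signalling strategies~\cite{lw,hk}. Lemma~\ref{lem:definetti} iterates the de Finetti reduction with a fixed marginal~\cite{ckr,fr}, and the passage to purifications is the one behind random purification~\cite{twz}. That a composite quantum alternative can be harder to reject than each of its members was shown in~\cite{bbh}. Mosonyi, Szil\'agyi and Weiner~\cite{msw} exhibited this using geometric means. The Szeg\H{o} mean is the Hilbert space case of interpolation of families of norms~\cite{ccrsw}. A related obstruction is the failure of simultaneous typicality found by Collins~\cite{collins}.

\section{The one-shot bounds}
All systems are finite-dimensional, logarithms are to base two, and operators are extended by the identity where needed. We identify a channel with its Choi operator $J=\sum_{a,a'}\ket a\bra{a'}\otimes\cN(\ket a\bra{a'})$.

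\begin{definition}[Network]
A network is a channel $J$ from $A=A_1\cdots A_L$ to $B=B_1\cdots B_K$, together with a finite set of messages. Each message $e$ belongs to one sender and is wanted by a nonempty set of receivers. The inputs are \emph{classical} if $J$ is block diagonal in the standard product basis of $A$. A \emph{coupling} on $S\subseteq[K]$ is a channel from $A$ to $B_S$ whose marginal channel to each $B_k$, $k\in S$, agrees with that of $J$.
\end{definition}

\begin{definition}[Code, Error]
Let message $e$ take $M_e$ values. A code is a channel in which sender $j$ inputs her messages $m_j$ and obtains $A_j$, while receiver $k$ inputs $B_k$ and obtains a guess $\hat m_k$ of the messages he wants. Its transposed Choi operator is a family $Z(\hat m|m)\succeq0$ on $AB$ with $\sum_{\hat m}\tr_AZ(\hat m|m)=\Id$. We require it to be \emph{non-signalling}:
\begin{itemize}
\item for each sender $j$, the operator $\tr_{A_j}Z(\hat m|m)$ does not depend on $m_j$;
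\item for each receiver $k$, the operator $\sum_{\hat m_k}Z(\hat m|m)$ acts as the identity on $B_k$.
\end{itemize}
When the code is connected to the network, the guesses $\hat m$ occur with probability $\tr[Z(\hat m|m)J]$. The error is the probability, for uniform messages, that some guess is wrong.
\end{definition}

This is the model of~\cite{lm,xwd}. For a party $v$, we write $\tr_v$ for discarding its output, which is a partial trace for a sender and a sum for a receiver. Discarding the outputs outside a set $I$ of parties leaves a family $Z_I$ that involves only the parties in $I$.

\begin{definition}[Causal channel]
An \emph{order on $S$} is a linear order $\pi$ of all senders and the receivers in $S$. A channel $\Theta$ from $A$ to $B_S$ is \emph{$\pi$-causal} if, for every initial segment $I$, the output in $I$ depends only on the inputs in $I$. In other words, $\Theta$ is the last member of a chain of operators $\Theta_I\succeq0$ with $\Theta_\emptyset=1$ and
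\[
\Theta_{I\cup j}=\Theta_I\otimes\Id_{A_j},\qquad \tr_{B_k}\Theta_{I\cup k}=\Theta_I,
\]
according as the next party is a sender $j$ or a receiver $k$. We write $M(\pi)$ for the product of $M_e$ over the late messages.
\end{definition}

We use the following instance of semidefinite duality~\cite{gw}. For $X\succeq0$, the maximum of $\tr[X\Theta]$ over $\pi$-causal $\Theta$ equals the minimum of $X_\emptyset$ over chains $X_I\succeq0$ whose last member dominates $X$ and which satisfy
\begin{equation}\label{eq:dual}
\tr_{A_j}X_{I\cup j}\preceq X_I,\qquad X_{I\cup k}\preceq X_I\otimes\Id_{B_k}.
\end{equation}
If all senders come first, every channel is causal. Hence, if $\tr[X\Theta]\le\delta$ for all channels $\Theta$, then $X\preceq\delta\sigma'$ for some state $\sigma'$ on $A$.

Consider operators $Q_S$ on $AB_S$, for $S\subseteq[K]$, such that $Q_\emptyset=\sigma$ is a state and $0\preceq Q_S\preceq\sigma$. Our bounds involve three conditions.
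\begin{enumerate}
\item[(Q1)] $\tr[Q_{[K]}J]\ge1-\eps$.
\item[(Q2)] There is a state $\sigma'$ on $A$ with $\sum_{S\supseteq G}(-1)^{|S\setminus G|}Q_S\succeq-\delta\sigma'$ for all $G\subseteq[K]$.
\item[(Q3)] $\tr[Q_S\Theta]\le\lambda/M(\pi)$ whenever $\pi$ is an order on $S$ with a late message and $\Theta$ is $\pi$-causal.
\end{enumerate}

\begin{theorem}\label{thm:oneshot}
The following hold for every network.
\begin{enumerate}
\item[(a)] A code with error $\eps$ yields operators satisfying (Q1)--(Q3) with $\delta=0$ and $\lambda=1$.
\item[(b)] Operators satisfying (Q1)--(Q3) with $\lambda=\delta\in(0,1]$ yield a code with error at most $\eps+c\sqrt\delta$, where $c$ depends only on $L+K$.
\end{enumerate}
\end{theorem}
Thus the two bounds differ by about $\log\frac1\delta$ bits per message.

\subsection{Proof of Theorem~\ref{thm:oneshot}(a)}
Let $Q_S$ be the average over $m$ of the sum of $Z(\hat m|m)$ over those $\hat m$ that are correct on $S$. It acts trivially on the other receivers. Condition (Q1) is immediate. The alternating sum in (Q2) is the operator of the event that exactly the receivers in $G$ are correct, so it is positive.

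For (Q3), let $I$ be an initial segment of $\pi$ and put $v_I=\sum_m\tr[Z_I(m|m)\Theta_I]$. Here $m$ ranges over the values of the messages sent or wanted in $I$, and all guesses are correct. We have $v_\emptyset=1$. Adding a receiver $k$ does not increase $v_I$, because the new sum is part of the sum over all $\hat m_k$. Adding a sender multiplies $v_I$ by the sizes of her messages that no earlier receiver wants. At the end we obtain
\[
\tr[Q_S\Theta]\prod_eM_e\le\prod_{e\text{ not late}}M_e ,
\]
as required. \qed

\subsection{Proof of Theorem~\ref{thm:oneshot}(b)}
Constants in this subsection depend only on $r=L+K$. We give each receiver an extra output $\bot$, which is finally replaced by an arbitrary guess. Let $\theta_v$ be a default output for party $v$: the maximally mixed state for a sender, and $\bot$ for a receiver. Let $E_v=\theta_v\otimes\tr_v$ reset the output of $v$. These maps commute, and $\tr_v(\id-E_v)=0$.

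\begin{lemma}\label{lem:dominate}
Let $W(\hat m|m)\succeq0$. Suppose that for every order $\pi$ of all parties there are positive families $W^\pi_I$, one for each initial segment $I$ and involving only its parties, such that
\[
W\preceq W^\pi_{\mathrm{all}},\qquad \tr_vW^\pi_{I\cup v}\preceq W^\pi_I,\qquad W^\pi_\emptyset\le\eta,
\]
where $v$ is the party following $I$. Then $W\preceq O(\eta)Z$ for some code $Z$.
\end{lemma}
\begin{proof}
The parallel sum $(\sum_{i=1}^tX_i^{-1})^{-1}$, defined by a limit for singular $X_i$, is dominated by every $X_i$. It dominates $X/t$ if $0\preceq X\preceq X_i$ for all $i$.

For a sequence $\alpha$ of distinct parties, let $I(\alpha)$ be the set of the remaining ones. Let $W_\alpha$ be the parallel sum of $W^\pi_{I(\alpha)}$ over the orders ending in $\alpha$. If $v\in I(\alpha)$, then $\tr_vW_\alpha\preceq W^\pi_{I(\alpha)\setminus v}$ for every $\pi$ ending in $v\alpha$. Hence $\tr_vW_\alpha\preceq r!\,W_{v\alpha}$. Put
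\[
F_I=(2r\cdot r!)^{-|I|}\sum_{\alpha:\,I(\alpha)=I}W_\alpha .
\]
Then $\tr_vF_I\preceq F_{I\setminus v}/(2r)$ for every $v\in I$. Also $F_\emptyset\le r!\,\eta$ and $W\preceq O(1)F_{\mathrm{all}}$. Consider
\[
Y=\sum_I\theta_{I^c}\otimes\prod_{v\in I}(\id-E_v)F_I
=\sum_I\theta_{I^c}\otimes\sum_{I'\supseteq I}(-1)^{|I'\setminus I|}\tr_{I'\setminus I}F_{I'} .
\]
In the first expression, $\tr_v$ kills the terms with $v\in I$, and the other terms ignore the input of $v$. So $Y$ is non-signalling, with total weight $F_\emptyset$. In the second expression, each inner sum dominates $(1-\sinh\frac12)F_I\succeq0$. So $Y\succeq F_{\mathrm{all}}$, and we take $Z=Y/F_\emptyset$. (If $F_\emptyset=0$, then $W=0$.)
\end{proof}

\paragraph{A signed code:} Let $s(S)$ be the set of senders of messages wanted in $S$, and put $\tilde Q_S=\prod_{j\in s(S)}(\id-E_j)Q_S$. Write $m^{(k)}$ for the correct guess of receiver $k$, and use brackets for indicators. Define
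\[
Z^0(\hat m|m)=\sum_S\tilde Q_S\prod_{k\in S}\big([\hat m_k=m^{(k)}]-[\hat m_k=\bot]\big)\prod_{k\notin S}[\hat m_k=\bot].
\]
Discarding the output of a party in $S$ or $s(S)$ kills the term $S$, and this term ignores the inputs of all other parties. Hence $Z^0$ is non-signalling and normalized.

Let $m^G$ be the output that is correct on $G$ and $\bot$ elsewhere. Then $Z^0$ is supported on these outputs, and $Z^0(m^G|m)=\sum_{S\supseteq G}(-1)^{|S\setminus G|}\tilde Q_S$. This operator need not be positive.

\paragraph{The negative part:} Fix $G$, and put
\[
U=\sum_{S\supseteq G}(-1)^{|S\setminus G|}Q_S,\qquad V=\sum_{S\supseteq G}Q_S,\qquad \Sigma=\sigma+\sigma'.
\]
We claim that there is an $N_G\succeq0$ with
\begin{equation}\label{eq:NG}
U\succeq-N_G,\qquad N_G\preceq O(\delta^{1/2})\Sigma,\qquad N_G\preceq O(\delta^{-1/2})V.
\end{equation}
On the support of $\Sigma$, conjugate $U$ and $V$ by $\Sigma^{-1/2}$ to obtain $u$ and $w$. Then $u\succeq-\delta$ and $-w\preceq u\preceq w\preceq2^K$. Split a vector as $y+z$ according to the spectral subspaces $\{w>\delta\}$ and $\{w\le\delta\}$. Since $|\bra yu\ket z|\le\|w^{1/2}y\|\,\|w^{1/2}z\|$,
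\[
\bra{y+z}u\ket{y+z}\ge-\delta\|y\|^2-\delta^{1/2}\bra yw\ket y-(1+\delta^{-1/2})\bra zw\ket z .
\]
So $u\succeq-2^{K+1}\delta^{-1/2}\min(w,\delta)$. Conjugating back gives \eqref{eq:NG}.

With $E_D=\prod_{j\in D}E_j$, set
\[
W_G=N_G+\sum_{S\supseteq G}\ \sum_{\emptyset\ne D\subseteq s(S)}E_D(Q_S).
\]
Then $Z^0(m^G|m)+W_G\succeq0$. For $G=[K]$ this sum dominates $Q_{[K]}$.

Let $\pi$ be an order of all parties and $\pi_G$ the induced order on $G$. We claim that
\begin{equation}\label{eq:WG}
\tr[W_G\Theta]\le O(\sqrt\delta)/M(\pi_G)\qquad\text{for every $\pi$-causal }\Theta.
\end{equation}
For the term $N_G$, use the second inequality of \eqref{eq:NG} if $\pi_G$ has no late message. Otherwise use the third, together with (Q3). Next, $\tr[E_D(Q_S)\Theta]=\tr[Q_S\Theta']$, where $\Theta'$ replaces the inputs in $D$ by default states, applies $\Theta$, and keeps $B_S$. This channel is causal for the order on $S$ obtained by moving $D$ to the end. That order has a late message because $D\subseteq s(S)$, and every message late for $\pi_G$ is still late. So (Q3) applies again, which proves \eqref{eq:WG}.

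\paragraph{Restoring positivity:} We apply Lemma~\ref{lem:dominate} to the family $[\hat m=m^G]\,W_G$. Given $\pi$, take a chain $X_I$ for $W_G$ as in \eqref{eq:dual}, with $X_\emptyset\le O(\sqrt\delta)/M(\pi_G)$. Call a message \emph{fixed} by $I$ if its sender is in $I$ or a receiver in $I\cap G$ wants it. Let $\chi_I$ indicate that the messages and guesses of the parties in $I$ agree with $(m,m^G)$ for some $m$. Put
\[
W^\pi_I=\chi_I\,X_I\prod_{e\text{ late for }\pi_G,\ \text{not fixed by }I}M_e .
\]
When a sender is added, the product is unchanged and $\chi_I$ does not increase. When a receiver is added, the number of his consistent outputs equals the factor removed from the product. So the lemma applies with $\eta=O(\sqrt\delta)$.

Summing over $G$, we obtain a code $Z^1$ and a constant $c$ with $c\sqrt\delta\,Z^1(m^G|m)\succeq W_G$ for all $G$ and $m$. Then $(Z^0+c\sqrt\delta Z^1)/(1+c\sqrt\delta)$ is a code. By (Q1), it succeeds with probability at least $(1-\eps)/(1+c\sqrt\delta)$. \qed

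\section{Existence of good tests}
We first recast \eqref{eq:main} in a form that is easier to work with. Fix a vector $R$ of nonnegative rates. For $\Theta\succeq0$ on $AB_S$, let $R(\Theta)$ be the largest $R(\pi)$ such that $\Theta$ is a positive multiple of a $\pi$-causal channel, and $0$ if there is no such $\pi$.

\begin{definition}[Cover]
Cut the unit circle into $N$ equal closed arcs. Positive definite operators $\Theta_1,\dots,\Theta_N$ on $AB_S$ form a \emph{cover} if there is a square matrix polynomial $f$ such that $f(0)f(0)^\dagger$ is a coupling on $S$ and $ff^\dagger\preceq\Theta_i$ on the $i$-th arc. For a state $\sigma$ on $A$, let $\cR(\sigma)$ be the set of rate vectors such that every cover, for every $S$, satisfies
\begin{equation}\label{eq:cover}
\sum_iR(\Theta_i)\le\sum_i\log\tr[\sigma\Theta_i].
\end{equation}
\end{definition}

For $Q\succeq0$, the function $\log\|Q^{1/2}f(z)^{\otimes n}\|_2^2$ is subharmonic. Therefore
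\begin{equation}\label{eq:jensen}
\tr\big[Q\,(f(0)f(0)^\dagger)^{\otimes n}\big]\le\prod_i\tr\big[Q\,\Theta_i^{\otimes n}\big]^{1/N}
\end{equation}
for every bounded analytic $f$ with $ff^\dagger\preceq\Theta_i$ almost everywhere on the $i$-th arc.

\begin{lemma}\label{lem:integral}
Let $R\in\cR(\sigma)$, and let $f$ be a matrix polynomial with $f(0)f(0)^\dagger$ a coupling. Let $b\ge0$ be continuous on the circle. Suppose that each $f(z)f(z)^\dagger$ with $|z|=1$ is dominated by some $\Theta(z)$ with $2^{-R(\Theta(z))}\tr[\sigma\Theta(z)]\le b(z)$. Then the average of $\log b$ over the circle is nonnegative.
\end{lemma}
\begin{proof}
Fix $\eta>0$ and choose $z_i$ in the $i$-th arc. For large $N$, the operators $\Theta(z_i)+\eta\Id$ form a cover. Adding $\eta\Id$ does not decrease $R(\cdot)$, since $\Id$ is a multiple of a channel that is causal for every order. So the Riemann sums of $\log(b+\eta\dim B_S)$ are nonnegative. Let $N\to\infty$ and then $\eta\to0$.
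\end{proof}

We will use a standard consequence of Schur--Weyl duality. If $\dim C'\ge\dim C$, then $\Sym^n(C\otimes C')=\bigoplus_\lambda V_\lambda(C)\otimes V_\lambda(C')$, where the $V_\lambda$ are irreducible representations of the unitary groups. This gives the following.
\begin{enumerate}
\item[(SW)] The map $X\mapsto X\otimes\Id$ is a $*$-isomorphism from the permutation-invariant operators on $C^{\otimes n}$ onto the operators on $\Sym^n(C\otimes C')$ that commute with $U^{\otimes n}$ for all unitaries $U$ on $C'$.
\end{enumerate}
We write $d_n$ for the dimension of the symmetric subspace under discussion. It is polynomial in $n$.

\begin{lemma}\label{lem:tests}
Let $\sigma$ be positive definite, $R\in\cR(\sigma)$, $\emptyset\neq S\subseteq[K]$ and $\gamma>0$. There are $\xi,c>0$ and, for all large $n$, an operator $0\preceq T_S\preceq\sigma^{\otimes n}$ on $(AB_S)^{\otimes n}$ such that
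\begin{enumerate}
\item[(i)] $\tr[T_S\Theta^{\otimes n}]\ge1-2^{-cn}$ for every channel $\Theta$ whose marginal to each $B_k$ is within $\xi$ of that of $J$;
\item[(ii)] $\tr[T_S\Theta^{\otimes n}]\le2^{-n(R(\pi)-4\gamma)}$ for every order $\pi$ on $S$ and every $\pi$-causal $\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard a square matrix $\phi$ on $AB_S$ as a vector that purifies $\phi\phi^\dagger$, with Hilbert--Schmidt norm $\|\phi\|$. For each $\pi$, the set
\[
\{\phi:\ \phi\phi^\dagger\preceq\sigma^{1/2}\Theta\sigma^{1/2}\text{ for some $\pi$-causal }\Theta\}
\]
is compact, convex and circled, and is a neighbourhood of $0$. So it is the unit ball of a norm $\|\cdot\|_\pi$. Put
\[
\nu(\phi)=\min\Big\{\|\phi\|,\ \min_\pi2^{-R(\pi)/2}\|\phi\|_\pi\Big\},\qquad\Gamma=\{\nu\le1\}.
\]
There is a $C\ge1$ with $\|\phi\|\le C\nu(\phi)$ and $\nu(\phi+\chi)\le\nu(\phi)+C\|\chi\|$. Let $\Lambda$ be the compact set of purifications of the states $\sigma^{1/2}\tilde J\sigma^{1/2}$, where $\tilde J$ is a coupling on $S$.

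\smallskip\noindent\emph{Parameters.} Choose $t\in(0,1)$ with $\log(1+C^2t)\le\gamma/4$, and then $\beta\in(0,1)$ with $\beta\log(2/t)\le\gamma/4$. There is a $\kappa\in(0,\gamma/4]$ such that, for large $n$, some real polynomial $q$ of degree at most $\beta n$ satisfies
\[
q(0)=1,\qquad|q(j)|\le2^{-3\kappa n}\quad(j=1,\dots,n).
\]
This is the small-error approximation of the NOR function~\cite{bcwz}. Explicitly, multiply $\prod_{i\le an}(1-x/i)$ by the Chebyshev polynomial of degree $\lfloor\beta n/2\rfloor$ for $[an,n]$, normalized at $0$. On $1,\dots,n$ the product has modulus at most $\exp(n(a\ln\frac ea-\beta\sqrt a)+O(1))$, and we take $a$ small.

\smallskip\noindent\emph{A polynomial.} Poletsky's theorem~\cite{poletsky} states that, for an upper semicontinuous function on $\mathbb C^d$, the infimum of its boundary averages over the analytic discs centred at $x$ is plurisubharmonic in $x$ or identically $-\infty$. Let $\Phi$ be this envelope of $\log\nu$. Then $\Phi\le0$ on $\Gamma$, and $\Phi(2^\kappa x)=\kappa+\Phi(x)$.

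Let $\psi\in\Lambda$. For a polynomial disc $f$ centred at $\psi$, Lemma~\ref{lem:integral} applies to $\sigma^{-1/2}f$ with $b=\nu(f)^2$. Taylor approximation extends the conclusion to discs analytic near the closed unit disc. Hence $\Phi(\psi)\ge0$ and $\Phi(2^\kappa\psi)>0$.

The plurisubharmonic and polynomial hulls of a compact subset of $\mathbb C^d$ coincide~\cite[Theorem 4.3.4]{hormander}. So some polynomial $P$ has $\sup_\Gamma|P|\le1<|P(2^\kappa\psi)|$. Since $\Gamma$ is circled, the $O(j)$ homogeneous parts of $P^j$ are bounded by $1$ on $\Gamma$. For large $j$, one of them has modulus greater than $1$ at $2^\kappa\psi$. We thus obtain a homogeneous $p$, of some degree $l\ge1$, with
\[
|p|\le\nu^l,\qquad|p(\psi)|>2^{-\kappa l}.
\]
The second inequality is an open condition. So finitely many polynomials serve all $\psi$ in an open set $\Lambda'\supseteq\Lambda$, and the estimates below are uniform over unit vectors $\psi\in\Lambda'$.

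\smallskip\noindent\emph{A vector close to $\psi^{\otimes n}$.} Define $u\in\Sym^n$ by
\[
\langle u,\phi^{\otimes n}\rangle=\big(p(\phi)/p(\psi)\big)^{\lfloor n/l\rfloor}\langle\psi,\phi\rangle^{\,n\bmod l}.
\]
This equals $1$ at $\psi$, and has modulus at most $C^l2^{\kappa n}\nu(\phi)^n$. Averaging over the unit sphere gives $\|u\|\le\sqrt{d_n}\,C^l2^{\kappa n}$. Let the operator $\mathsf N$ count the tensor factors orthogonal to $\psi$, and put $v=q(\mathsf N)u$. For large $n$,
\begin{equation}\label{eq:v1}
\|v-\psi^{\otimes n}\|\le2^{-3\kappa n}\|u\|\le2^{-\kappa n}.
\end{equation}
Fix $\phi\in\Gamma$, with component $\phi_\perp$ orthogonal to $\psi$. Let
\[
g(z)=\langle u,z^{\mathsf N}\phi^{\otimes n}\rangle=\langle u,(\phi+(z-1)\phi_\perp)^{\otimes n}\rangle .
\]
On $|z-1|=t$ we have $|g|\le C^l2^{\kappa n}(1+C^2t)^n$. Newton's formula gives $q(x)=\sum_{i\le\beta n}q_i\binom xi$ with $|q_i|\le2^i$, so $\langle v,\phi^{\otimes n}\rangle=\sum_iq_i\,g^{(i)}(1)/i!$. By Cauchy's estimate, for large $n$,
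\begin{equation}\label{eq:v2}
|\langle v,\phi^{\otimes n}\rangle|\le(n+1)(2/t)^{\beta n}C^l2^{\kappa n}(1+C^2t)^n\le2^{\gamma n}.
\end{equation}

\smallskip\noindent\emph{The test.} Choose $\phi_1,\dots,\phi_{d_n}\in\Gamma$ whose $n$-th powers span the largest volume in $\Sym^n$. By Cramer's rule, every $\phi^{\otimes n}$ with $\phi\in\Gamma$ is a combination of these powers with coefficients of modulus at most $1$. Put
\[
\Omega=2^{-3\gamma n}\sum_i\ket{\phi_i}\bra{\phi_i}^{\otimes n},\qquad T=(\Id+\Omega)^{-1}\quad\text{on }\Sym^n.
\]
Then $\langle\phi^{\otimes n},T\phi^{\otimes n}\rangle\le d_n^2\,2^{3\gamma n}\nu(\phi)^{2n}$ for all $\phi$. The operator $\Id-T$ is dominated by both $\Id$ and $\Omega$. So \eqref{eq:v1} and \eqref{eq:v2} give, for unit $\psi\in\Lambda'$,
\[
\|(\Id-T)^{1/2}\psi^{\otimes n}\|\le2^{-\kappa n}+\sqrt{d_n}\,2^{-\gamma n/2}.
\]
By compactness, for small $\xi$ every purification of $\sigma^{1/2}\Theta\sigma^{1/2}$, with $\Theta$ as in (i), lies in $\Lambda'$. With $\Theta$ as in (ii), every purification has $\nu^2\le2^{-R(\pi)}$. Average $T$ over the unitaries of the purifying system. By (SW), the result is given by an operator $0\preceq T'\preceq\Id$ on $(AB_S)^{\otimes n}$. Take $T_S=(\sigma^{1/2})^{\otimes n}T'(\sigma^{1/2})^{\otimes n}$.
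\end{proof}

These tests have been checked only against memoryless channels. The next lemma shows that this is enough.

\begin{lemma}\label{lem:definetti}
Let $X\succeq0$ on $(AB_S)^{\otimes n}$ be permutation invariant, with $\tr[X\Theta^{\otimes n}]\le\eta$ for all $\pi$-causal $\Theta$. Then $\tr[X\Xi]\le\poly(n)\,\eta$ for all $\pi$-causal channels $\Xi$ on $n$ copies.
\end{lemma}
\begin{proof}
We may assume that $\Xi$ is permutation invariant. We show by induction on $I$ that $\Xi_I\preceq\poly(n)\int\Theta_I^{\otimes n}d\mu$, for a probability measure $\mu$ on single-copy causal operators. Adding a sender is trivial.

To add a receiver $k$, let $C$ be one copy of the systems in $I$. Purify $\Xi_{I\cup k}$ by $\Psi\in\Sym^n(C\otimes C')$, where $C'=B_kE$ and $E\cong CB_k$. Let $\bar\Psi$ be the average of $\ket\Psi\bra\Psi$ over the unitaries of $C'$. By invariance, $\bra\Psi\bar\Psi^{-1}\ket\Psi=\mathrm{rank}\,\bar\Psi$, so $\ket\Psi\bra\Psi\preceq d_n\bar\Psi$.

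By (SW), an inequality between the marginals on $C^{\otimes n}$ of two such averages implies the same inequality between the averages. So $\bar\Psi$ is at most $\poly(n)$ times a mixture of $n$-th powers of purifications of the operators $\Theta_I$. Tracing out $E$ turns each purification into an extension of $\Theta_I$ to $B_k$, and every such extension is causal.
\end{proof}

\section{Asymptotics}
\begin{definition}
A rate vector is achievable if there are codes for $J^{\otimes n}$ with error tending to $0$ and $\liminf\frac1n\log M_e\ge R_e$ for all $e$. The capacity region is the closure of the set of achievable vectors.
\end{definition}

\begin{theorem}\label{thm:general}
Suppose that a network has one sender or has classical inputs.
\begin{enumerate}
\item[(a)] Its capacity region is $\bigcup_\sigma\cR(\sigma)$, which is the closure of the union over positive definite $\sigma$. For classical inputs, diagonal $\sigma$ suffice.
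\item[(b)] Let $\sigma$ be positive definite. Then $R\in\cR(\sigma)$ if and only if \eqref{eq:main} holds for all $S$, all $\tilde\rho=\sigma^{1/2}\tilde J\sigma^{1/2}$ with $\tilde J$ a coupling on $S$, and all positive definite states $\tau_i=\sigma^{1/2}\Theta_i\sigma^{1/2}$, where $R(\tau_i):=R(\Theta_i)$.
\item[(c)] If $J$ has algebraic entries, the maximum over the region of any nonnegative rational combination of the rates is computable to any accuracy.
\end{enumerate}
\end{theorem}

With one sender, a channel is $\pi$-causal exactly when its marginal to the receivers who precede the sender is constant. Moreover, $\sigma^{1/2}J\sigma^{1/2}$ is the output on a pure state with reference marginal $\sigma$. So Theorem~\ref{thm:main} is a special case.

The union in (a) is closed, because \eqref{eq:cover} is a closed condition on $(\sigma,R)$. The right side of \eqref{eq:cover} is concave in $\sigma$, and is nonnegative by \eqref{eq:jensen} with $Q=\sigma$ and $n=1$. Hence $R\in\cR(\sigma)$ implies $(1-\gamma)R\in\cR((1-\gamma)\sigma+\gamma\theta)$, where $\theta$ is maximally mixed. This proves the assertion about the closure.

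\paragraph{Achievability:} Let $\sigma$ be positive definite and $R\in\cR(\sigma)$. Delete the messages of rate zero, and fix $0<\gamma<\min_eR_e/5$. We use a main block of $n$ channel uses and, for each receiver, a pilot block of $n'=\lceil\gamma n\rceil$ uses. Put $M_e=\lfloor2^{n(R_e-5\gamma)}\rfloor$.

On the main block take the tests $T_S$ of Lemma~\ref{lem:tests}, with a common $\xi$, and let $T_\emptyset=\sigma^{\otimes n}$. On pilot block $k$, tomography of the Choi state gives an operator $0\preceq P_k\preceq\theta^{\otimes n'}$ on $(AB_k)^{\otimes n'}$. It accepts the true channel with probability tending to $1$. It accepts a memoryless channel whose marginal to $B_k$ is at distance more than $\xi$ with uniformly exponentially small probability. Writing a bar for the average over permutations of all uses, put
\[
P_S=\bigotimes_{k\in S}P_k\otimes\bigotimes_{k\notin S}\theta^{\otimes n'},\qquad
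Q_S=\overline{P_S\otimes T_S},\qquad Q_S^0=\overline{P_S\otimes\sigma^{\otimes n}} .
\]
Condition (Q1) holds with $\eps\to0$. If $\pi$ has a late message, then $2^{-n(R(\pi)-4\gamma)}\le2^{-\gamma n}/M(\pi)$. So Lemmas~\ref{lem:tests} and~\ref{lem:definetti} give (Q3) with $\lambda\to0$.

For (Q2), note first that the alternating sums of the $Q_S^0$ are positive, since
\[
\sum_{S\supseteq G}(-1)^{|S\setminus G|}P_S=\bigotimes_{k\in G}P_k\otimes\bigotimes_{k\notin G}(\theta^{\otimes n'}-P_k).
\]
The operator $Q^0_S-Q_S\succeq0$ describes the event that the pilots of $S$ pass and the main test fails. For every memoryless channel this has exponentially small probability: either all its marginals are within $\xi$, so that Lemma~\ref{lem:tests}(i) applies, or one pilot rejects. Lemma~\ref{lem:definetti} extends the bound to all channels. By the remark following \eqref{eq:dual}, $Q_S^0-Q_S\preceq o(1)\,\sigma'_S$ for a state $\sigma'_S$. So (Q2) holds with $\delta\to0$ and $\sigma'$ the average of these states.

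Theorem~\ref{thm:oneshot}(b) now gives codes with vanishing error and rates $(R_e-5\gamma)/(1+K\gamma)$. Let $\gamma\to0$.

\paragraph{Converse:} Since the union is closed, it suffices to prove the following.
\begin{claim}\label{claim}
Let $0<\gamma<1$. If a code for $t$ uses has error at most $\gamma/(2K)$, then the rates $R_e=\max\{0,((1-\gamma)\log M_e-1)/t\}$ lie in some $\cR(\sigma)$. For classical inputs, $\sigma$ can be taken diagonal.
\end{claim}
\begin{proof}
For classical inputs we may assume that the code dephases each $A_j$. Run $\ell$ independent copies of the code, and put $n=\ell t$. Let $Q_S$ be the operator of the event that all receivers in $S$ are correct in at least $(1-\gamma)\ell$ copies, averaged over permutations of the $n$ uses. Let $\sigma_n=Q_\emptyset$.

Under a coupling $\tilde J$, each receiver has the same error as under $J$. The union bound and Hoeffding's inequality give
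\begin{equation}\label{eq:c1}
\tr[Q_S\tilde J^{\otimes n}]\ge1-e^{-\ell\gamma^2/2}.
\end{equation}
Apply Theorem~\ref{thm:oneshot}(a) to the code that carries the messages of a given set of copies, and sum over these sets. For every $\pi$-causal $\Xi$ on $n$ copies we get
\begin{equation}\label{eq:c2}
\tr[Q_S\Xi]\le\min\{1,\,2^\ell M(\pi)^{-(1-\gamma)\ell}\}\le2^{-nR(\pi)}.
\end{equation}

Next we find a state $\varphi_n$ on $A$ and a projector $\Pi$ on $A^{\otimes n}$ with
\begin{equation}\label{eq:c3}
\tr[\Pi\sigma_n]\ge1/\poly(n),\qquad\Pi\sigma_n\Pi\preceq\poly(n)\,\varphi_n^{\otimes n}.
\end{equation}
For classical inputs, take the most likely type and its type class. For one sender, let $\omega$ be the marginal on $A^{\otimes n}$ of the maximally mixed state on $\Sym^n(A\otimes A)$. It commutes with all tensor powers, and $\sigma_n\preceq d_n\omega$. A symmetric purification of $\sigma_n$ has overlap at least $d_n^{-1/2}$ with the $n$-th power of some unit vector. Let $\varphi_n$ be the marginal of that vector, and let $\Pi=\{\omega\preceq4d_n\varphi_n^{\otimes n}\}$. Then $\tr[(\Id-\Pi)\varphi_n^{\otimes n}]\le1/(4d_n)$, so the overlap forces $\tr[\Pi\sigma_n]\ge1/(4d_n)$. Also $\Pi\sigma_n\Pi\preceq4d_n^2\varphi_n^{\otimes n}$, which proves \eqref{eq:c3}.

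Put $Q'=\Pi Q_S\Pi$. It still satisfies \eqref{eq:c2}. Indeed, for classical inputs $Q'\preceq Q_S$, and for one sender the channel $\Pi\Xi\Pi+(\Id-\Pi)\Xi(\Id-\Pi)$ is again $\pi$-causal. Together with \eqref{eq:c3}, this gives for every $\Theta\succeq0$
\begin{equation}\label{eq:c4}
\tr[Q'\Theta^{\otimes n}]\le\poly(n)\big(2^{-R(\Theta)}\tr[\varphi_n\Theta]\big)^n.
\end{equation}

On operators $X,Y$ on $A^{\otimes n}$, consider the positive forms $\tr[XQ_SY^\dagger\tilde J^{\otimes n}]$ and $\tr[X(\sigma_n-Q_S)Y^\dagger\tilde J^{\otimes n}]$. Their sum is $\tr[X\sigma_nY^\dagger]$. Applying Cauchy--Schwarz to each, with $X=\Pi$ and $Y=\Id$, and using \eqref{eq:c1}, we obtain
\[
\tr[\Pi\sigma_n]\le\tr[Q'\tilde J^{\otimes n}]^{1/2}+e^{-\ell\gamma^2/4}.
\]
Hence $\tr[Q'\tilde J^{\otimes n}]\ge1/\poly(n)$ for large $\ell$.

The states $\varphi_n$ do not depend on $S$ or $\tilde J$. Let $\sigma$ be a limit point. Given a cover, insert the last bound and \eqref{eq:c4} in \eqref{eq:jensen}, take $n$-th roots, and pass to the limit. The result is \eqref{eq:cover}.
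\end{proof}

\paragraph{The relative entropy form:} Suppose $R\in\cR(\sigma)$, and take the test $T'$ from the proof of Lemma~\ref{lem:tests}. It accepts $\tilde\rho^{\otimes n}$ with probability tending to $1$, and $\tau_i^{\otimes n}$ with probability at most $2^{-n(R(\tau_i)-4\gamma)}$. By \eqref{eq:jensen} for the spectral factor $F$,
\[
-\frac1n\log\tr\big[T'\,\Sz(\tau_1,\dots,\tau_N)^{\otimes n}\big]\ge\frac1N\sum_iR(\tau_i)-4\gamma .
\]
The converse part of the quantum Stein lemma~\cite{hp} bounds the upper limit of the left side by $D(\tilde\rho\,\|\,\Sz(\tau_1,\dots,\tau_N))$. This proves \eqref{eq:main}.

Conversely, assume \eqref{eq:main}, and take a cover with polynomial $f$. Put $c_i=\tr[\sigma\Theta_i]$ and $\tau_i=\sigma^{1/2}\Theta_i\sigma^{1/2}/c_i$. Let $F$ be the spectral factor of the $\tau_i$, and $o$ that of the scalars $c_i$. Then $(oF)^{-1}\sigma^{1/2}f$ is a contraction on the circle, and hence at $0$. So $\tilde\rho\preceq(\prod_ic_i)^{1/N}\Sz(\tau_1,\dots,\tau_N)$. The right side of \eqref{eq:main} is therefore at most $\frac1N\sum_i\log c_i$, which gives \eqref{eq:cover}. This proves (b).

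\paragraph{Computability:} The existence of a code with given length, message sizes and rational error is decidable by Tarski's theorem. Enumerating codes and applying Claim~\ref{claim} and (a) gives lower bounds that converge to the maximum.

For upper bounds, fix $S$, $N$, the degree of $f$, and an order (or none) for each $\Theta_i$. The corresponding covers form a semialgebraic set defined over the real algebraic numbers. Its algebraic points are dense in it and can be enumerated. List all these covers, starting with the single operator $(\dim A)\Id$ on $AB$, which bounds the rates. Each initial part of the list defines a compact set of pairs $(\sigma,R)$. The maximum over this set is computable, since for each $\sigma$ it is a bounded linear program with nonnegative right sides that are Lipschitz in $\sigma$. By compactness, these maxima decrease to the true one. We stop when the two bounds are close enough. This completes the proof of Theorem~\ref{thm:general}. \qed

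\section{Classical and classical-quantum channels}
\subsection{Proof of Theorem~\ref{thm:classical}}
Let $\sigma$ be a distribution $p$ of full support. The classical $\pi$-causal channels are the products $\prod_{k\in S}\Theta_k(y_k\mid x_{<k},y_{<k})$. For a classical coupling $\tilde\rho$, minimizing over the factors gives
\[
\inf_{\tau\ \pi\text{-causal}}D(\tilde\rho\|\tau)=\sum_{k\in S}H[Y_k\mid X_{<k}Y_{<k}]-H[Y_S\mid X].
\]
This is the sum in \eqref{eq:classical}. So \eqref{eq:main} with $N=1$ implies \eqref{eq:classical}.

Conversely, assume \eqref{eq:classical}, and let $\Delta$ dephase all systems. It preserves couplings and causality. By \eqref{eq:jensen} with $n=1$, each diagonal entry of $\Sz(\tau_1,\dots,\tau_N)$ is at most the geometric mean of the corresponding entries of the $\tau_i$. By data processing,
\[
D\big(\tilde\rho\,\|\,\Sz(\tau_1,\dots,\tau_N)\big)\ge\frac1N\sum_iD(\Delta\tilde\rho\,\|\,\Delta\tau_i)\ge\frac1N\sum_iR(\tau_i).
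\]
The right side of \eqref{eq:classical} is continuous in $p$, so taking the closure amounts to allowing all $p$. Theorem~\ref{thm:general} now gives the result. Dephasing a code shows that classical devices suffice. \qed

\medskip
For the interference channel, the orders $(X_2,Y_1,X_1)$ and $(Y_1,X_1,Y_2,X_2)$ give \eqref{eq:ic1} and \eqref{eq:ic2}. Up to exchanging the users, the other orders are redundant. If only message $1$ is late, the marginal of a causal channel to $Y_1$ ignores $X_1$, and data processing reduces the inequality to \eqref{eq:ic1}. If both are late, the last party is a sender, say $X_2$. Every causal channel is then also causal for $(Y_1,X_1,Y_2,X_2)$.

\subsection{Proof of Theorem~\ref{thm:example}}
Put $H=h(4/9)=0.991\ldots$ and $\zeta_0=\sqrt{4/5}$. For $\zeta\in\mathbb C$, let
\[
\ket{\phi_x(\zeta)}=\ket{\mathrm e}+x\zeta\ket{\mathrm o},\qquad
\ket{\mathrm e}=\frac{2\ket{00}+\ket{11}}{\sqrt5},\qquad\ket{\mathrm o}=\frac{\ket{01}+\ket{10}}{\sqrt2}.
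\]
The joint output on input $x$ is $\sqrt{5/9}\,\ket{\phi_x(\zeta_0)}$. Its marginals are pure, so every coupling has this output. For uniform $X$ we get $I[X;B_1B_2]=H$ and $I[X;B_k]=h(1/3)>H/2$. Thus $(H/2,H/2)$ lies in Sato's region.

The capacity region is compact and closed under decreasing rates. It therefore suffices to exclude $R_1+R_2=H$. Suppose that such a pair lies in $\cR(\sigma)$, and assume by symmetry that $R_1\ge H/2$.

\paragraph{Three dominating operators:} Write $\phi_x=\ket{\phi_x(\zeta)}\bra{\phi_x(\zeta)}$. The off-diagonal entry of its marginal on $B_1$ is $xs$, where $s=(2\bar\zeta+\zeta)/\sqrt{10}$. Each of the following operators dominates $\phi_x$:
\[
\phi_x,\qquad(1+|\zeta|)\big(\ket{\mathrm e}\bra{\mathrm e}+|\zeta|\,\ket{\mathrm o}\bra{\mathrm o}\big),\qquad
\phi_x+\begin{pmatrix}|s|&-xs\\-x\bar s&|s|\end{pmatrix}\otimes\ket0\bra0 .
\]
Their traces do not depend on $x$. The second operator does not depend on $x$ at all, so it is causal for an order in which both messages are late. The marginal of the third on $B_1$ does not depend on $x$, so message $1$ can be made late. Put
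\[
b(\zeta)=\tfrac59\min\big\{1+|\zeta|^2,\ \ 2^{-H}(1+|\zeta|)^2,\ \ 2^{-H/2}(1+|\zeta|^2+2|s|)\big\}.
\]
Apply Lemma~\ref{lem:integral} to $f(z)=\sqrt{5/9}\sum_x\ket x\bra x\otimes\ket{\phi_x(\zeta(z))}\bra{00}$. It shows that the boundary average of $\log b(\zeta(z))$ is nonnegative for every polynomial $\zeta(z)$ with $\zeta(0)=\zeta_0$. By dominated convergence, the same holds for every bounded analytic $\zeta(z)$ with this centre.

\paragraph{A violating disc:} Let $a(\zeta)=\frac89\log(|\zeta|/\zeta_0)$. The three entries of the minimum give, in turn,
\begin{align*}
\log b-a&\le O(\eta^2)&&\text{on }|\zeta|=e^\eta\zeta_0,\\
\log b-a&\le0&&\text{on }|\zeta|=4/5,\\
\log b-a&\le\log(1+2\sqrt2/9)-H/2<-0.1&&\text{at }\zeta=i\zeta_0 .
\end{align*}
Let $w$ map the disc conformally onto the strip $\ln\frac45<\mathrm{Re}\,w<\ln\zeta_0+\eta$, with $w(0)=\ln\zeta_0$, and take $\zeta=e^w$. The function $a(\zeta(z))$ is bounded and harmonic, so its boundary average is $0$.

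For small $\eta>0$, the third bound persists, with $-0.05$ in place of $-0.1$, on a segment of fixed length of the right edge around $\mathrm{Im}\,w=\pi/2$. By the Poisson formula for the strip, this segment has harmonic measure at least $c\eta$ for a constant $c>0$. So the boundary average of $\log b$ is at most $O(\eta^2)-0.05\,c\eta$. This is negative for small $\eta$, a contradiction. \qed

\end{document}
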